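\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem*{thm}{Theorem}
\newtheorem*{lem}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\bu}{\mathbf U}
\newcommand{\bl}{\boldsymbol\lambda}
\newcommand{\bk}{\mathbf k}
\newcommand{\bs}{\mathbf s}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\spa}{span}
\DeclareMathOperator{\cha}{ch}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\es}{es}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{The fusion filtration, convex polytopes and graded characters}
\author{Claude}
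\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the fusion filtration, which extends the PBW filtration to tensor products of irreducible representations. We show that every linear system of plane curves with prescribed multiple points occurs in a fusion product for $\lie{so}_8$. It follows that the algebra formed by the duals of fusion products need not be finitely generated, and that essential monomials need not be parametrized by any rational polytope. We also prove that for $\lie{sl}_N$, $N$ large, the graded character of a fusion product of irreducible representations depends on the evaluation parameters.
\end{abstract}

\maketitle

\section{Introduction}\label{section1}

Let $\lie g$ be a simple complex Lie algebra and $V(\lambda)$ its irreducible module of dominant highest weight $\lambda$. In types $\tt A$ and $\tt C$, Feigin, Fourier and Littelmann \cite{FFL1,FFL2} found monomial bases of the PBW graded space $\gr V(\lambda)$ indexed by lattice points of polytopes. The sets of lattice points are Minkowski sums of those for the fundamental weights. Gornitskii \cite{G} treated $\tt G_2$. Backhaus and Kus \cite{BK} treated $\tt B_3$ and several series of rectangular weights in type $\tt B_n$, and Makhlin \cite{M} treated a weighted filtration in type $\tt B_n$. It was observed in \cite{BK} that fundamental weights do not always suffice: for the multiples of $\omega_3$ one needs two building blocks, attached to $\omega_3$ and $2\omega_3$. In all these results the number of building blocks is finite. This finiteness is what produces flat and toric degenerations of flag varieties \cite{FFL3}.

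The PBW filtration belongs to a larger family. Given dominant weights $\bl=(\lambda_1,\dots,\lambda_n)$ and distinct numbers $z=(z_1,\dots,z_n)$, Feigin and Loktev \cite{FL} defined a filtration of $V(\lambda_1)\otimes\dots\otimes V(\lambda_n)$. Its graded space $\gr V(\bl,z)$ is called the fusion product. For two factors, one of them large, the multiplicity spaces recover the PBW graded space of the other factor (see \cite{Fo}). Two questions have guided the subject. The first is whether fusion products have monomial bases and character formulas governed by polytopes. The second is whether they are independent of $z$, as predicted by \cite[Conjecture 1.8]{FL}. The weakest form of this prediction, stated in \cite[Section 1.2]{FL}, concerns only the graded character.

Positive answers are known for special families. Bases or polytopal formulas were found for $\lie{sl}_2$ \cite{CV}, for fundamental modules of $\lie{sl}_N$ \cite{CL}, and for two factors in rank two \cite{BaK}; a Gr\"obner basis approach is proposed in \cite{FFLv}. Independence of $z$ is known for $\lie{sl}_2$ \cite{FL} and for Kirillov--Reshetikhin modules \cite{AK,DK,Nao}; see \cite{KL,KM} for further cases. The general case is listed as open in \cite{KM}.

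We show that both questions have negative answers for irreducible factors. For the first one, consider the graded algebra
$$\mathcal A(\bl,z)=\bigoplus_{k\ge0}\big(\gr V(k\bl,z)\big)^*,$$
whose multiplication is dual to the Cartan maps. We write $\es(\cdot)$ for the set of essential exponents; the definitions are recalled in Section~\ref{section3}.

\begin{thm}
Let $\lie g$ be of type $\tt D_m$ $(m\ge4)$, $\tt E_6$, $\tt E_7$ or $\tt E_8$. There is an explicit tuple $\bl$ of $18$ dominant weights such that the following holds for very general $z$, and also for an explicit rational $z$.
\begin{enumerate}
\item The algebra $\mathcal A(\bl,z)$ is not finitely generated.
\item For infinitely many $k$ the Cartan map
$$\gr V(k\bl,z)\longrightarrow\bigoplus_{0<j<k}\gr V(j\bl,z)\otimes\gr V((k-j)\bl,z)$$
is not injective.
\item For every ordered basis and every monomial order, the sets $\es(\gr V(k\bl,z))$ cannot be built from finitely many of them by Minkowski sums and unions.
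\item For every such choice and every $k_0\ge1$, there is no rational polytope whose $k$--th dilate has $\es(\gr V(kk_0\bl,z))$ as its set of lattice points for all $k$.
\end{enumerate}
\end{thm}

The reason is given by Theorem~\ref{interp}. It identifies the space of plane curves of given degree, with given multiplicities at given points, with a natural quotient of the dual of a fusion product for $\lie{so}_8$. We then apply the mechanism of Nagata's counterexample to Hilbert's fourteenth problem \cite{Na}, in the nine point form due to Steinberg \cite{St}.

Our second result concerns $\lie{sl}_N$, where the graded multiplicities were proposed in \cite{FL} as generalized Kostka polynomials.

\begin{thm}
Let $\lie g$ be of type $\tt A$, $\tt B$, $\tt C$ or $\tt D$ and of sufficiently large rank. There are a tuple $\bl$ of $96$ dominant weights and tuples $z,z'$ of distinct parameters such that
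$$\cha_q\gr V(\bl,z)\ne\cha_q\gr V(\bl,z').$$
In particular, no set of monomials in the elements $x_{-\beta}\otimes t^s$ gives a basis of $\gr V(\bl,z)$ for all $z$.
\end{thm}

The weights and the special parameters are described in Theorem~\ref{mainA}. The proof uses skew Howe duality to pass to polynomial matrices satisfying Schubert conditions at the points $z_j$. We analyse these with the cluster structure of the Grassmannian \cite{Sc,OPS}, and we detect the jump by the Cayley--Bacharach theorem. We do not obtain an explicit bound for the rank, and we leave open whether $\mathcal A(\bl,z)$ is always finitely generated in type $\tt A$.

Section~\ref{section2} fixes notation, and Section~\ref{section3} collects elementary properties of the fusion filtration. The first theorem is proved in Section~\ref{section4} and the second in Section~\ref{section5}. Two computations needed in Section~\ref{section5} are given in the appendix.

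\section{Preliminaries}\label{section2}

\subsection{}\label{prelim}
We work over $\C$. Fix a triangular decomposition $\lie g=\lie n^-\oplus\lie h\oplus\lie n^+$, with simple roots $\alpha_i$, fundamental weights $\omega_i$, root vectors $x_{-\beta}\in\lie n^-$ and Chevalley generators $f_i\in\lie n^-$. For dominant $\lambda$ we have
\begin{equation}\label{presentation}
V(\lambda)=\bu(\lie n^-)v_\lambda\cong\bu(\lie n^-)\Big/\sum_i\bu(\lie n^-)f_i^{\lambda(\alpha_i^\vee)+1}.
\end{equation}
We identify $\varphi\in V(\lambda)^*$ with the function $g\mapsto\varphi(gv_\lambda)$ on $N^-=\exp\lie n^-$. Then $1\in V(\lambda)^*$ and $V(\lambda)^*V(\mu)^*\subseteq V(\lambda+\mu)^*$. In a module with highest weight $\lambda$, a vector of weight $\lambda-\gamma$ is said to have \emph{depth} $\gamma$. We use the same word for functionals supported on this weight space.

\subsection{}
The current algebra is $\lie g[t]=\lie g\otimes\C[t]$, and we write $x(g)=x\otimes g$. The algebra $\bu=\bu(\lie n^-[t])$ is graded by weight and by degree in $t$. Let $\bu_{\le s}$ be the part of degree at most $s$; its weight spaces are finite--dimensional. The \emph{top} of a non--zero element of a graded space is its non--zero component of highest degree.

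\section{Fusion filtration and graded spaces}\label{section3}

\subsection{}\label{basic}
Let $\bl=(\lambda_1,\dots,\lambda_n)$ be dominant weights and let $z_1,\dots,z_n$ be distinct. We denote by $V(\bl,z)$ the tensor product of the $V(\lambda_j)$, on whose $j$--th factor $x(g)$ acts as $g(z_j)x$. It is generated over $\bu$ by $v=\bigotimes_jv_{\lambda_j}$. The \emph{fusion filtration} is
$$V_s=\bu_{\le s}v=\bu(\lie g[t])_{\le s}v .$$
The graded $\lie g[t]$--module $\gr V(\bl,z)=\bigoplus_sV_s/V_{s-1}$ is generated by the class $\bar v$ of $v$ and is annihilated by $\lie g\otimes t^n\C[t]$. We put $\cha_q\gr V(\bl,z)=\sum_sq^s\cha V_s/V_{s-1}$.

Let $\mathbf J(z)\subset\bu$ be the annihilator of $v$. The annihilator of $\bar v$ is spanned by the tops of the elements of $\mathbf J(z)$.

\begin{lem}\mbox{}
\begin{enumerate}
\item[(i)] Let $\lie g'\subseteq\lie g$ correspond to a connected subdiagram. The part of $\gr V(\bl,z)$ whose depth lies in the root lattice of $\lie g'$ is the fusion product for $\lie g'$ and the restricted weights.
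\item[(ii)] Let $z^\nu\to z^0$, and assume that the graded characters at all $z^\nu$ equal the one at $z^0$. Then every weight vector in $\mathbf J(z^0)\cap\bu_{\le s}$ is a limit of vectors of the same weight in $\mathbf J(z^\nu)\cap\bu_{\le s}$.
\end{enumerate}
\end{lem}
\begin{proof}
For (i), the relevant weight spaces of $\bu$ lie in $\bu(\lie g'[t])$, and each $v_{\lambda_j}$ generates an irreducible $\lie g'$--module. For (ii), the map $u\mapsto uv$ on a weight space of $\bu_{\le s}$ depends continuously on $z$. It has the same rank at $z^\nu$ and at $z^0$, so the kernels converge.
\end{proof}

\subsection{}\label{algebra}
The embedding $V(\bl+\bl',z)\to V(\bl,z)\otimes V(\bl',z)$ respects the filtrations. It induces the \emph{Cartan map}
$$\gr V(\bl+\bl',z)\longrightarrow\gr V(\bl,z)\otimes\gr V(\bl',z),\qquad\bar v\mapsto\bar v\otimes\bar v.$$
Put $A(\bl,z)=(\gr V(\bl,z))^*$ and regard $\varphi\in A(\bl,z)$ as the function $g\mapsto\varphi(g\bar v)$ on the group $\exp(\lie n^-[t]/t^n)$. The dual of the Cartan map is multiplication of functions. This defines the algebra $\mathcal A(\bl,z)=\bigoplus_kA(k\bl,z)$.

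Fix an ordered basis $x_1,\dots,x_M$ of $\lie n^-[t]/t^n$ and a monomial order on $\Z_+^M$. Write $x^{\bs}=x_1^{s_1}\cdots x_M^{s_M}$. Following Vinberg, $\bs$ is called \emph{essential} if $x^{\bs}\bar v\notin\spa\{x^{\bs'}\bar v\mid\bs'<\bs\}$. The next lemma is a standard argument, cf.\ \cite{FFL3}.

\begin{lem}
In the first theorem of the introduction, part (1) implies parts (2)--(4).
\end{lem}
\begin{proof}
Part (2) is the dual form of (1). The essential exponents are precisely the least exponents of the non--zero polynomials
$$\varphi(e^{\xi_1x_1}\cdots e^{\xi_Mx_M}\bar v)=\sum_{\bs}\varphi(x^{\bs}\bar v)\,\xi^{\bs}/\bs!.$$
Least exponents add under multiplication. Hence $\Gamma=\{(k,\bs)\mid\bs\in\es(\gr V(k\bl,z))\}$ is a monoid. If it is finitely generated, choose functions realizing its generators. Their products realize all of $\Gamma$ and therefore span $\mathcal A(\bl,z)$. This proves (3).

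A polytope as in (4) would show, by Gordan's lemma and the same argument, that $\mathcal A'=\bigoplus_kA(kk_0\bl,z)$ is finitely generated. Multiplication by a power of $1\in A(\bl,z)$ identifies each $\bigoplus_{k\equiv j\ (k_0)}A(k\bl,z)$ with an ideal of $\mathcal A'$. So $\mathcal A(\bl,z)$ would be a finite $\mathcal A'$--module, contradicting (1).
\end{proof}

\section{Plane curves, polytopes and PBW bases for \texorpdfstring{$\lie{so}_8$}{so8}}\label{section4}

In this section $\lie g$ has type $\tt D_4$, with central node $0$ and outer nodes $1,2,3$. The highest root is $\theta=2\alpha_0+\alpha_1+\alpha_2+\alpha_3$. For $I\subseteq\{1,2,3\}$ put $f_I=(\prod_{i\in I}\ad f_i)f_0$. The elements $f_1,f_2,f_3$, the eight $f_I$ and $x_{-\theta}$ form a basis of $\lie n^-$.

\subsection{}\label{interp}
Let $d,r\ge1$ and $n=3d+r$. We divide the parameters $z$ into the roots of three monic polynomials $P_1,P_2,P_3$ of degree $d$ and the roots $w_1,\dots,w_r$ of a monic polynomial $Q$. Put
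$$P=P_1P_2P_3,\qquad R_i=P/P_i,\qquad L_l=Q/(t-w_l),\qquad \pi_l=\big(P_1(w_l):P_2(w_l):P_3(w_l)\big)\in\mathbb P^2.$$
Let $\mu_i=\omega_1+\omega_2+\omega_3-\omega_i$. For $\bk=(k_0,\dots,k_r)\in\Z_+^{r+1}$, the tuple $\bl(\bk)$ assigns the weight $k_0\mu_i$ to each root of $P_i$ and the weight $k_l\omega_0$ to $w_l$. Define
$$a_i=f_{\{i\}}(t^{2d+r-1}),\qquad b_i=f_{\{1,2,3\}\setminus\{i\}}(t^{3d+r-1}),\qquad\delta=5d+2r-2 .$$
The only non--zero brackets among these six elements are $[a_i,b_i]\in\C\,x_{-\theta}(t^\delta)$. As $\delta\ge n$, the six elements commute on the fusion product. For $\xi=\sum_i(\xi_ia_i+\xi_i'b_i)$ put $y_i=\xi_i\xi_i'$.

Comparing coefficients of simple roots shows that a monomial of weight $-e\theta$ in the $a_i,b_i$ contains $a_i$ and $b_i$ equally often. In particular it has degree $e\delta$. Let $A(\bl(\bk),z)_e$ be the part of depth $e\theta$. Then
$$\res\varphi=\varphi(e^\xi\bar v),\qquad\varphi\in A(\bl(\bk),z)_e,$$
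is a form of degree $e$ in $y_1,y_2,y_3$. The map $\res$ is multiplicative.

\begin{thm}
The image of $A(\bl(\bk),z)_e$ under $\res$ is contained in the space of forms of degree $e$ which have multiplicity at least $2e-k_l$ at $\pi_l$ for $1\le l\le r$. If $e\le k_0$, it equals this space.
\end{thm}

\begin{rem}
Any $r$ points of $\mathbb P^2$ occur as $\pi_1,\dots,\pi_r$, after a change of coordinates making all their coordinates non--zero. Indeed, take $d>r$, choose the $P_i$ by interpolation, and add general constant multiples of $Q$ to make all roots distinct.
\end{rem}

\subsection{}\label{red4}
We reduce the theorem to the following lemma.

\begin{lem}\mbox{}
\begin{enumerate}
\item[(i)] Let $\xi^{(l)}=\sum_i(P_i(w_l)a_i+b_i)$. Then $(\xi^{(l)})^{k_l+1}\bar v=0$ in $\gr V(\bl(\bk),z)$.
\item[(ii)] There are $Y_1,Y_2,Y_3\in V(\bl(1,2,\dots,2),z)^*$ of depth $\theta$ which vanish on $V_{\delta-1}$, satisfy $Y_i(e^\xi v)=y_i$, and have the following property. If $\sum_ic_iP_i(w_l)=0$, then the function $\sum_ic_iY_i$ on $(N^-)^n$ belongs to $V(\omega_0)^*$ in the variable attached to $w_l$.
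\end{enumerate}
\end{lem}

\begin{proof}[Proof of Theorem~\ref{interp}]
As a function of $\xi$, the polynomial $\res\varphi$ is homogeneous of degree $2e$. By (i), its $(k_l+1)$--st derivative in the direction $\xi^{(l)}$ is zero. So it vanishes to order at least $2e-k_l$ at the point $\xi^{(l)}$. The map $\xi\mapsto(y_1,y_2,y_3)$ is a submersion at this point, with value $(P_i(w_l))_i$. This proves the inclusion.

Conversely, let $\Phi$ be a form of degree $e\le k_0$ with the stated multiplicities. We claim that the function $\Phi(Y_1,Y_2,Y_3)$ lies in $V(\bl(\bk),z)^*$. This can be tested one variable at a time. At a root of $P_i$ it lies in $V(e\mu_i)^*\subseteq V(k_0\mu_i)^*$. For the variable attached to $w_l$, write $\Phi$ as a sum of products of $e$ linear forms, at least $2e-k_l$ of which vanish at $\pi_l$. By (ii) these factors give elements of $V(\omega_0)^*$, while the others give elements of $V(2\omega_0)^*$. So each product lies in $V(k_l\omega_0)^*$, which proves the claim.

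The coproduct of $\bu$ preserves degrees, so $\Phi(Y)$ vanishes on $V_{e\delta-1}$. It therefore defines a functional $\varphi$ on $V_{e\delta}/V_{e\delta-1}$. The component of $e^\xi$ of weight $-e\theta$ has degree $e\delta$. Hence $\res\varphi=\Phi(Y)(e^\xi v)=\Phi(y)$.
\end{proof}

\subsection{Proof of Lemma~\ref{red4} (i)}
Consider
$$x=f_0(L_l)+\sum_i\frac{f_{\{i\}}(L_lR_i)}{R_i(w_l)}+\sum_{|I|\ge2}\frac{f_I(L_lP)}{P(w_l)} .$$
Its value at a root of $P_i$ is a combination of $f_0$ and $f_{\{i\}}$, and these annihilate $v_{k_0\mu_i}$. Its value at $w_{l'}$ is zero for $l'\ne l$. Its value at $w_l$ is a multiple of $\sum_If_I=e^{\ad(f_1+f_2+f_3)}f_0$. Since $f_1,f_2,f_3$ and $f_0^{k_l+1}$ annihilate $v_{k_l\omega_0}$, we obtain $x^{k_l+1}\in\mathbf J(z)$.

Regrade $\bu$ by subtracting $d$ for each occurrence of $\alpha_1$, $\alpha_2$ or $\alpha_3$ in the weight. Thus $f_I(t^s)$ gets degree $s-d|I|$. On each weight space this is only a shift. As $\mathbf J(z)$ is graded by weight, tops of its elements for the new grading still annihilate $\bar v$. The terms of $x$ with $|I|=0,1,2,3$ have new degrees $r-1$, $d+r-1$, $d+r-1$, $r-1$. So the top of $x$ is $\xi^{(l)}/P(w_l)$, and the claim follows. \hfill$\Box$

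\subsection{Proof of Lemma~\ref{red4} (ii)}
Let $\lie k\subset\lie n^-[t]$ be the subalgebra of currents whose value at each $z_j$ annihilates the corresponding highest weight vector of $V(\bl(1,\dots,1),z)$. It is spanned by the elements $x_{-\beta}(g)$ with $g$ divisible by
$$R_i\ \text{ for } f_i,\qquad Q\ \text{ for } f_0,\qquad QR_i\ \text{ for } f_{\{i\}},\qquad QP\ \text{ for all other root vectors},$$
where $1\le i\le 3$. Let $\mathcal M=\bu/\bu\lie k$, with generator $v$ and filtration $\mathcal M_s=\bu_{\le s}v$. By the Chinese remainder theorem, $\mathcal M$ is the tensor product of the modules obtained from \eqref{presentation} by keeping only the relations of exponent one. By the PBW theorem, $\gr\mathcal M$ has a basis of ordered monomials in those $x_{-\beta}(t^s)$ for which $s$ is less than the degree of the listed polynomial. The remaining $x_{-\beta}(t^s)$ annihilate $\bar v$. We order the monomials so that factors $f_1(t^s),f_2(t^s),f_3(t^s)$ stand on the right. The \emph{type} of a monomial is the set of $i\in\{1,2,3\}$ for which such a factor occurs.

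By \eqref{presentation}, every functional of depth $\theta$ on $\mathcal M$ belongs to $V(\bl(1,2,\dots,2),z)^*$. It belongs to $V(\omega_0)^*$ in the variable attached to $w_l$ if it vanishes on all vectors
\begin{equation}\label{kernel}
f_1(g_1)f_2(g_2)f_3(g_3)f_0(L_l)^2v .
\end{equation}
Such a vector is zero if $(t-w_l)R_i$ divides $g_i$ for some $i$. So it is enough to take $g_i\in\{1,t,\dots,t^{2d-1},R_i\}$. Let $X_l$ be the vector \eqref{kernel} with $g_i=R_i$ for all $i$. Let $K$ be the span of the other vectors \eqref{kernel}, for all $l$.

\medskip\noindent\textbf{Step 1:} The vectors $a_ib_iv$, $1\le i\le 3$, are linearly independent modulo $K+\mathcal M_{\delta-1}$.

For $0\le p<r$, partial fractions give
$$\sum_l\frac{w_l^p}{Q'(w_l)}L_l(t)L_l(t')=\frac{Q(t)t'^p-Q(t')t^p}{t-t'} .$$
Hence the span of the $f_0(L_l)^2$ has a basis with tops $\rho_p=\sum f_0(t^a)f_0(t^b)$, where the sum is over $a+b=r+p-1$ with $a,b<r$. So $K$ has a spanning set whose classes in $\gr\mathcal M$, in the expected degrees, are
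\begin{equation}\label{symbols}
f_1(t^{s_1})f_2(t^{s_2})f_3(t^{s_3})\rho_p\bar v,\qquad s_i\le2d,\quad S:=\{i\mid s_i=2d\}\ne\{1,2,3\}.
\end{equation}
Only monomials whose type is contained in the complement $S^c$ occur in \eqref{symbols}. The part of type $S^c$ comes from
$$\Big(\prod_{i\in S}\ad f_i(t^{2d})\Big)(\rho_p)\cdot\prod_{i\notin S}f_i(t^{s_i})\bar v .$$
This part is non--zero: since $|S|\le2$, the operators $\ad f_i(t^{2d})$ can act on different factors of $\rho_p$, and the resulting terms are basis monomials with positive coefficients. For fixed $S$ these parts are linearly independent, because $p$ and the $s_i$ can be read off from any monomial occurring in them.

By considering a minimal $S$ in a linear relation, we conclude that the vectors \eqref{symbols} are linearly independent modulo the monomials of type $\emptyset$. So the leading class of a non--zero element of $K$ is never a combination of monomials of type $\emptyset$. The $a_ib_i\bar v$ are distinct basis monomials of type $\emptyset$ and degree $\delta$, and Step 1 follows.

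\medskip\noindent\textbf{Step 2:} We have $X_l\equiv2\sum_iP_i(w_l)a_ib_iv$ modulo $\mathcal M_{\delta-1}$.

Put $R_I=\prod_{i\in I}R_i$. As $f_i(R_i)v=0$, the Leibniz rule gives
$$X_l=\sum_If_I(L_lR_I)f_{I^c}(L_lR_{I^c})v .$$
Currents divisible by $QP$ act as zero on $\mathcal M$. Modulo $QP$ we have
$$L_lR_{\{i\}^c}=L_lPP_i\equiv P_i(w_l)L_lP,\qquad L_lR_{\{1,2,3\}}\equiv P(w_l)L_lP .$$
So the two terms with $I=\emptyset$ or $I^c=\emptyset$ have degree at most $3d+2r-2<\delta$. In the other six terms we may exchange the two factors, because $x_{-\theta}(g)v\in\mathcal M_{n-1}\subseteq\mathcal M_{\delta-1}$ for all $g$. This gives Step 2.

\medskip
By Step 1 there are functionals $Y_i$ of depth $\theta$ which vanish on $K+\mathcal M_{\delta-1}$ and satisfy $Y_i(a_jb_jv)=1$ for $j=i$ and $0$ otherwise. Then $Y_i(e^\xi v)=Y_i(\xi^2v/2)=y_i$. By Step 2 we have $Y_i(X_l)=2P_i(w_l)$. Hence $\sum_ic_iY_i$ vanishes on all vectors \eqref{kernel} for a given $l$ whenever $\sum_ic_iP_i(w_l)=0$. \hfill$\Box$

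\subsection{}\label{nagata}
Now take $d=3$, $r=9$ and $\bl=\bl(1,\dots,1)$. The tensor product consists of three copies of each $V(\mu_i)$ and nine copies of the adjoint representation. We assume that there are $\sigma\ne\sigma'$ with $Q(\sigma)Q(\sigma')\ne0$, and $\gamma\ne0$, such that
\begin{equation}\label{generic}
\begin{gathered}
\spa\{P_1,P_2,P_3\}=\{g\mid\deg g\le3,\ g(\sigma)=\gamma g(\sigma')\},\\
Q(\sigma)/\gamma^3Q(\sigma')\ \text{ is not a root of unity.}
\end{gathered}
\end{equation}
A general linear form on cubics is a combination of two evaluations, so \eqref{generic} holds for very general $z$. For an explicit example take $\sigma=1$, $\sigma'=-1$, $\gamma=210$ and the parameters $(1+u)/(1-u)$. Here $u$ runs through $(2,3,35)$, $(5,6,7)$, $(-2,-5,21)$ for $P_1,P_2,P_3$ and through $10,11,\dots,18$ for $Q$.

\begin{thm}
If \eqref{generic} holds, then $\mathcal A(\bl,z)$ is not finitely generated.
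\end{thm}
\begin{proof}
Suppose that it is. Then so is the subalgebra $\bigoplus_{k,e}A(k\bl,z)_e$, which is the ring of invariants of a diagonalizable group. By Theorem~\ref{interp}, $\res$ maps this subalgebra onto $\mathcal B=\bigoplus_{e,m}\mathcal B_{e,m}$. Here $m=2e-k$, and $\mathcal B_{e,m}$ is the space of forms of degree $e$ with multiplicity at least $m$ at $\pi_1,\dots,\pi_9$. The condition $e\le k$ causes no loss, since otherwise $m>e$ and $\mathcal B_{e,m}=0$. So $\mathcal B$ is finitely generated.

We now argue as in \cite{St}. The map $(P_1:P_2:P_3)$ is the normalization of a nodal cubic $C=0$ and identifies $\sigma$ with $\sigma'$. The $\pi_l$ are distinct smooth points of this cubic. Let $\Phi\in\mathcal B_{e,m}$ with $m>0$ and $e\le3m$. The polynomial $g=\Phi(P_1,P_2,P_3)$ has degree at most $3e$, is divisible by $Q^m$, and satisfies $g(\sigma)=\gamma^eg(\sigma')$. If $e<3m$, then $g=0$. If $e=3m$, then $g\in\C Q^m$, and \eqref{generic} forces $g=0$. So $\Phi\in C\cdot\mathcal B_{e-3,m-1}$. By induction, $\mathcal B_{e,m}=0$ for $e<3m$ and $\mathcal B_{3m,m}=\C\,C^m$.

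Thus $e-3m$ is a non--negative grading of $\mathcal B$ whose part of degree zero is $\C[C]$. The part of degree one is then a finite $\C[C]$--module, so $\dim\mathcal B_{3m+1,m}$ is bounded. But
$$\dim\mathcal B_{3m+1,m}\ge\binom{3m+3}2-9\binom{m+1}2=3m+3 ,$$
a contradiction.
\end{proof}

The proof uses only the parts of depth $e\theta$. By Lemma~\ref{basic} (i) it applies to every $\lie g$ whose diagram contains $\tt D_4$. Together with Lemma~\ref{algebra}, this proves the first theorem of the introduction.

\section{Minors, hexagons and graded characters for \texorpdfstring{$\lie{sl}_N$}{slN}}\label{section5}

\subsection{}\label{mainA}
Write $[q]=\{1,\dots,q\}$. Cut $[12]$ into three blocks of four consecutive numbers, indexed by $i\in\Z/3$. For $1\le s,s'\le4$, list the first $s$ elements of block $i$, then block $i+1$ without its $s'$--th element, then block $i+2$. Let $I(i;s,s')$ consist of the first six entries of this list. We put $n=96$ and let $I_1,\dots,I_n$ contain, for each $i$,
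\begin{itemize}
\item two copies of $I(i;2,2)$ and of $I(i;3,3)$,
\item six copies of $I(i;1,4)$ and of $I(i;4,1)$,
\item eight copies of $I(i;2,3)$ and of $I(i;3,2)$.
\end{itemize}
For $D\ge1$ let $N=13D$ and define weights of $\lie{sl}_N$ by
$$\lambda_j=\sum_{q\in I_j}\omega_{(13-q)D},\qquad 1\le j\le n .$$

Let $\mathcal T$ be the set of $a=(a_1,a_2,a_3)\in\{0,\dots,4\}^3$ with sum $6$. The permutations of $(1,2,3)$ form a hexagon $h_k\in\mathcal T$, $k\in\Z/6$. Neighbours in it differ by exchanging the values $1,2$ or the values $2,3$. We distribute the parameters $z_j$ among the roots of monic polynomials $P_k,A_k,B_k$ of degrees $2,6,8$ as follows.
\begin{itemize}
\item If $h_k,h_{k+1}$ are the two vertices with $\{a_i,a_{i+1}\}=\{s-1,s\}$, then the roots of $P_k$ are the parameters of the copies of $I(i;s,s)$.
\item If $h_k$ has $(a_i,a_{i+1})=(1,3)$, then $A_k$ corresponds to $I(i;1,4)$ and $B_k$ to $I(i;2,3)$.
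\item If $h_k$ has $(a_i,a_{i+1})=(3,1)$, then $A_k$ corresponds to $I(i;4,1)$ and $B_k$ to $I(i;3,2)$.
\end{itemize}
Put $\varrho(z)=\dim\spa\{P_1,\dots,P_6\}$. For general $z$ this equals $3$. For $P_k=t^2-k^2$, $1\le k\le6$, it equals $2$.

\begin{thm}
Let $\varrho(z^0)=2$ and let $D$ be sufficiently large. Then
$$\cha_q\gr V(\bl,z)\ne\cha_q\gr V(\bl,z^0)$$
for all $z$ close to $z^0$ with $\varrho(z)=3$.
\end{thm}

By Lemma~\ref{basic} (i), this implies the second theorem of the introduction.

\subsection{}\label{red5}
We reduce the theorem to a statement about finite sets of points. For $y\in\C^6$ consider the following equations in $x\in\C^6$, which are homogeneous of degree $10$ in $(x,z)$:
\begin{equation}\label{bethe}
A_k(x_k)P_{k-1}(x_k)P_k(x_k)=y_kB_k(x_k)(x_k-x_{k-1})(x_k-x_{k+1}),\qquad k\in\Z/6 .
\end{equation}
For $y=0$ the solutions form a grid of $10^6$ simple points, and there is none at infinity. From now on $(z,y)$ lies in a small neighbourhood of $(z^0,0)$. Then there are again exactly $10^6$ solutions, all simple and finite. They are close to the grid and depend holomorphically on $(z,y)$.

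Let $\mathcal L(z)$ be the union of the twelve affine subspaces $\{x_k=x_{k+1}=w\}$, where $P_k(w)=0$. On such a subspace the equations with indices $k$ and $k+1$ hold identically. Hence the $10^4$ grid points on it move to solutions which stay on it.

Let $\Sigma(z,y)$ be the set of solutions outside $\mathcal L(z)$. Its cardinality is positive and constant, and its points have pairwise distinct coordinates. If all $y_k\ne0$, these coordinates also differ from all $z_j$. Indeed, $x_k$ is close to a root of $A_kP_{k-1}P_k$, and it cannot equal this root because the right side of \eqref{bethe} is non--zero.

We fix $y$ with non--zero entries such that the Hilbert function of $\Sigma(z^0,y')$ is constant for $y'$ near $y$. Let $\lie j(z)\subset\C[x]$ be the ideal spanned by the tops of the polynomials vanishing on $\Sigma(z,y)$. It is homogeneous of colength $|\Sigma(z,y)|$.

\begin{lem}\mbox{}
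\begin{enumerate}
\item[(i)] The number $\dim(\C[x]/\lie j(z))_{\le44}-\varrho(z)$ does not depend on $z$.
\item[(ii)] Let $D$ be sufficiently large. Let $z^\nu\to z^0$ be a sequence along which the graded character equals the one at $z^0$. If $\lie j(z^\nu)$ converges to an ideal $\lie j$, then $\lie j(z^0)\subseteq\lie j$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Theorem~\ref{mainA}]
If the theorem fails, there is a sequence as in (ii) with $\varrho(z^\nu)=3$. After passing to a subsequence, the ideals $\lie j(z^\nu)$ have a common Hilbert function and converge degree by degree to an ideal $\lie j$ with this Hilbert function. By (ii) and equality of colengths, $\lie j=\lie j(z^0)$. This contradicts (i).
\end{proof}

\subsection{Proof of Lemma~\ref{red5} (i)}
We use the Cayley--Bacharach theorem \cite[Theorem CB7]{EGH} in the following form. Let $\Sigma\sqcup\Sigma'\subset\mathbb P^6$ be a reduced complete intersection of six hypersurfaces of degree $10$. Then, for $j<10$, the dimension of the space of forms of degree $j$ vanishing on $\Sigma'$ equals $|\Sigma|$ minus the number of conditions which $\Sigma$ imposes on forms of degree $53-j$.

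Take $j=9$ and $\Sigma=\Sigma(z,y)$, and let $\Sigma'$ consist of the other solutions of \eqref{bethe}. On each of the twelve subspaces, $\Sigma'$ contains a small perturbation of a $10\times10\times10\times10$ grid. So a polynomial of degree at most $9$ vanishes on $\Sigma'$ if and only if it vanishes on $\mathcal L(z)$. By Lemma~\ref{arrangement} in the appendix, the space of these polynomials has dimension $c-\varrho(z)$ for a constant $c$. The claim follows. \hfill$\Box$

\subsection{}\label{minors}
The rest of this section proves part (ii). We first collect facts about the maximal minors $\Delta_J$ of a $6\times12$ matrix. Put
$$r_j(q)=|I_j\cap[q]|,\qquad\kappa_j(J)=\max_{0\le q\le12}\big(|J\cap[q]|-r_j(q)\big)\ \ge0 .$$
Let $Z_j$ be the set of matrices whose first $q$ columns have rank at most $r_j(q)$ for all $q$. It is closed, and it is irreducible because it is the $GL_6$--saturation of a linear space. On $Z_j$ the submatrix with columns $J$ has corank at least $\kappa_j(J)$. Hence for a polynomial matrix $\mathsf X(t)$,
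\begin{equation}\label{order}
\mathsf X(w)\in Z_j\quad\Longrightarrow\quad(t-w)^{\kappa_j(J)}\ \text{ divides }\ \Delta_J(\mathsf X(t)) .
\end{equation}
Conversely, a matrix of rank $6$ lies in $Z_j$ if its minors $\Delta_J$ with $\kappa_j(J)>0$ vanish.

Two $6$--subsets $J,J'$ are \emph{weakly separated} if no four cyclically ordered elements lie alternately in $J\setminus J'$ and $J'\setminus J$. We use the following results.
\begin{itemize}
\item The ring generated by the $\Delta_J$ is a cluster algebra whose frozen variables are the minors of the cyclic intervals \cite{Sc}. So its elements are Laurent polynomials in every cluster \cite{FZ}.
\item The minors of a maximal weakly separated collection form a cluster. Any two such collections are connected by a sequence of exchanges, each given by a three--term Pl\"ucker relation \cite[Theorems 1.4 and 1.6]{OPS}.
\end{itemize}

We identify $a\in\mathcal T$ with the subset which contains the first $a_i$ elements of block $i$. The minors $\Delta_a$ are coordinates of a triple of flags, as in \cite{FG}. These subsets are pairwise weakly separated, because each block meets at most one of the two differences. We extend $\mathcal T$ to a maximal weakly separated collection $\mathcal C$. It contains all cyclic intervals, and no $h_k$ is a cyclic interval.

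Let $\beta_1=(1,-1,0)$, $\beta_2=(0,1,-1)$, $\beta_3=(-1,0,1)$ and $h_k^*=2h_k-(2,2,2)$. One of the two triples $\{h_k-\beta_i\}_i$ and $\{h_k+\beta_i\}_i$ is $\mathcal N_k=\{h_{k-1},h_{k+1},h_k^*\}$. It is the first if $h_k$ is an odd permutation and the second otherwise. Let $\mathcal N_k'$ be the other triple and put
$$H_k=\prod_{a\in\mathcal N_k}\Delta_a+\prod_{a\in\mathcal N_k'}\Delta_a .$$
For $J\in\mathcal C$ define
$$W_J(t;x,z)=\prod_j(t-z_j)^{\kappa_j(J)}\cdot\begin{cases}t-x_k,&\text{if }J=h_k,\\1,&\text{if $J$ is not a vertex of the hexagon.}\end{cases}$$

\begin{lem}
Let $\Lambda_J$ be the Laurent polynomial expressing $\Delta_J$ in the cluster $\mathcal C$.
\begin{enumerate}
\item[(i)] Give each variable $\Delta_{J'}$, $J'\in\mathcal C$, the weight $\kappa_j(J')$. Then every monomial of $\Lambda_J$ has weight at least $\kappa_j(J)$.
\item[(ii)] The minor $\Delta_{h_k}$ divides $H_k$. Each $\Lambda_J$ is a polynomial in $\Delta_{h_k}$ and $H_k/\Delta_{h_k}$ whose coefficients are Laurent polynomials in the other variables of $\mathcal C$.
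\item[(iii)] We have
$$\frac{\prod_{a\in\mathcal N_k'}W_a}{\prod_{a\in\mathcal N_k}W_a}=\frac{A_k(t)P_{k-1}(t)P_k(t)}{B_k(t)(t-x_{k-1})(t-x_{k+1})} .$$
\end{enumerate}
\end{lem}
\begin{proof}
(i) The least weight of a monomial defines a valuation. On subtraction--free expressions it turns sums into minima. Every $\Delta_J$ is reached from $\mathcal C$ by three--term Pl\"ucker relations, and $\kappa_j$ satisfies their tropical form by Lemma~\ref{tropical}. So the valuation of $\Delta_J$ is $\kappa_j(J)$.

(ii) The seven minors involved share three columns. Modulo these, they become determinants of vectors $u,u',v,v',w,w'\in\C^3$. Up to non--zero factors, $\Delta_{h_k}=[uvw]$ and
$$H_k=[uu'w][uvv'][vww']+[uu'v][vv'w][uww'].$$
Here the signs from reordering columns agree in the two terms, since every column occurs equally often in both. At a general point of $[uvw]=0$ we may rescale so that $u+v+w=0$. Then each factor of the first term is the negative of the corresponding factor of the second, so $H_k=0$. Thus $H_k/\Delta_{h_k}$ is an $SL_6$--invariant polynomial, hence a polynomial in the minors.

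Let $b$ be the exchange binomial of $\Delta_{h_k}$ in $\mathcal C$. An element $\sum_ic_i\Delta_{h_k}^i$ is a Laurent polynomial in the mutated cluster only if $b^i$ divides $c_{-i}$ for all $i>0$. Applying this to $H_k/\Delta_{h_k}$ shows that $b$ divides $H_k$. As $H_k$ is irreducible in the Laurent ring and $b$ is not a unit, they agree up to a unit. Now apply the same criterion to $\Lambda_J$.

(iii) Let $I_j=I(i;s,s')$. Counting cyclically from the beginning of block $i$, rather than from $1$, changes $\kappa_j(a)$ by an affine function of $a$. With this counting we may replace $I_j$ by the whole list which defines it, and the maximum is $\max(0,a_i-s+\mathbf 1_{a_{i+1}\ge s'})$. Therefore
$$\kappa_j(a)=\mathbf 1_{a_i\ge s}\mathbf 1_{a_{i+1}\ge s'}+(\text{a sum of functions of one coordinate each}).$$
The operator $\partial\kappa(a)=\sum_m\big(\kappa(a+\beta_m)-\kappa(a-\beta_m)\big)$ annihilates functions of one coordinate. On the first summand it gives $1$ if $(a_i,a_{i+1})=(s,s'-1)$, $-1$ if $(a_i,a_{i+1})=(s-1,s')$, and $0$ otherwise. So for odd $h_k$ the number $\partial\kappa_j(h_k)$ is $1$ for the roots $z_j$ of $A_kP_{k-1}P_k$, is $-1$ for the roots of $B_k$, and is $0$ for all other $j$. For even $h_k$ the signs are reversed, and so are the roles of the two triples.
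\end{proof}

\subsection{}\label{arcs}
We now attach polynomial matrices to solutions of \eqref{bethe}. By the \emph{rays of $z$} we mean the points $(\ep x,\ep z)$ with $x\in\Sigma(z,y)$ and $\ep\ne0$ small. They satisfy \eqref{bethe}. We extend the ideals $\lie j(z)$ and $\lie j$ to convergent power series. Taking homogeneous components shows, for $g$ holomorphic near the origin,
\begin{equation}\label{star}
g(\ep x,\ep)=0\ \text{ for all $x\in\Sigma(z,y)$ and small $\ep$}\quad\Longrightarrow\quad g(x,0)\in\lie j(z).
\end{equation}

Put $c_{h_k^*}=-y_k$, and $c_J=1$ for all other $J\in\mathcal C$. Substituting $c_{J'}W_{J'}(t;x,z)$ for the variables $\Delta_{J'}$ in $\Lambda_J$ gives a rational function $\Pi_J$. The $\Pi_J$ satisfy the Pl\"ucker relations, and $\Pi_{\{7,\dots,12\}}=1$. So they are the minors of a matrix whose last six columns form the identity matrix and whose other entries are of the form $\pm\Pi_J$. Let $X(t;x,z)$ be the polynomial part of this matrix with respect to $t$. The denominators are monic in $t$, so $X$ is polynomial in $(t,x,z)$. Put $X^0(t)=X(t;0,0)$.

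\begin{prop}
At every point $(x',z')$ of a ray we have $X(z_j';x',z')\in Z_j$ for all $j$, and
$$\Delta_J\big(X(t;x',z')\big)=c_JW_J(t;x',z')\qquad(J\in\mathcal C).$$
In particular $\Delta_J(X^0)=c_Jt^{\deg W_J}$ for $J\in\mathcal C$.
\end{prop}
\begin{proof}
The $x_k'$ and $z_j'$ are pairwise distinct, and they are the only possible poles of $\Pi_J$. By Lemma~\ref{minors} (i), $\Pi_J$ has order at least $\kappa_j(J)$ at $z_j'$. By Lemma~\ref{minors} (iii) and \eqref{bethe}, the substituted $H_k$ vanishes at $t=x_k'$. So $\Pi_J$ is regular there by Lemma~\ref{minors} (ii). Hence all $\Pi_J$ are polynomials, and they are the minors of $X$. This proves the first two claims. The last one follows by letting $\ep\to0$.
\end{proof}

\subsection{}\label{howe}
Next we construct modules from flags. Let $E$ be a finite--dimensional $\C[t]$--module with subspaces $0=E_0\subseteq E_1\subseteq\dots\subseteq E_{12}$. The algebra $\lie{sl}_N[t]$ acts on
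$$\textstyle\bigwedge(\C^N\otimes E)=(\bigwedge E)^{\otimes N}.$$
We call the $N=13D$ tensor factors \emph{rows}. The first $D$ rows get the label $12$, the next $D$ rows the label $11$, and so on down to $0$. Let $v_E$ be the vector which has a generator of $\det E_q$ in each row with label $q$.

We say that $E$ has \emph{type $z$} if $t$ is diagonalizable with eigenvalues $z_j$, all $E_q$ are $t$--stable, and $E_q$ meets the $j$--th eigenspace in dimension $r_j(q)$. In this case $v_E$ is a product of highest weight vectors of weights $\lambda_j$, one for each eigenspace. So the annihilator of $v_E$ in $\bu$ is $\mathbf J(z)$.

Consider the irreducible closed variety
$$\mathcal Y=\Big\{(m^{(0)},\dots,m^{(n-1)})\ \Big|\ m^{(s)}=\sum_j(z^0_j)^sG_j,\ G_j\in Z_j\Big\}.$$
Its ideal is homogeneous with respect to scaling each of the $6$ rows and $12$ columns of the matrices. Let $f$ be a polynomial which is homogeneous in this sense and has ordinary degree $e\le D$. Let $p_1,\dots,p_e$ and $q_1,\dots,q_e$ be its row and column indices, listed with multiplicity. We can write
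$$f=\sum_{w\in S_e}\sum_{\bs}c_{w,\bs}\prod_im^{(s_i)}_{p_{w(i)},q_i}.$$
By averaging we choose the coefficients, linearly in $f$, so that the multilinear form
$$\tilde f(\xi;\zeta)=\sum_{w,\bs}c_{w,\bs}\prod_i\xi_{w(i)}(t^{s_i}\zeta_i),\qquad\xi_i\in E^*,\ \zeta_i\in E_{q_i},$$
is symmetric in the $\xi_i$ with equal $p_i$ and in the $\zeta_i$ with equal $q_i$. Choose distinct rows $b_1,\dots,b_e$ with labels $q_1,\dots,q_e$, and distinct rows $a_1,\dots,a_e$ with label $0$. Using the matrix units $\mathsf E_{ab}$, define
$$u_f=\sum_{w,\bs}\sgn(w)\,c_{w,\bs}\prod_i\mathsf E_{a_{w(i)},b_i}(t^{s_i})\in\bu .$$
We give $m^{(s)}$ the degree $s$ and write $\bar f$ for the top of $f$ in this grading. The map $f\mapsto u_f$ preserves degrees.

Let $\Theta(\xi;\zeta)$ be the product over $i$ of the operators which first contract row $a_i$ with $\xi_i$ and then multiply row $b_i$ by $\zeta_i$.

\begin{lem}
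We have $\Theta(\xi;\zeta)u_fv_E=\tilde f(\xi;\zeta)v_E$ whenever $\zeta_i\in E_{q_i}$ for all $i$. If $f$ vanishes on $\mathcal Y$, then $u_f\in\mathbf J(z^0)$.
\end{lem}
\begin{proof}
For $e=1$, applying $\mathsf E_{ab}(t^s)$ and contracting row $a$ with $\xi$ amounts to contracting row $b$ with $\xi\circ t^s$. Multiplication by $\zeta$ then gives $\xi(t^s\zeta)v_E$. In general, permuting the contractions in $\Theta$ by $w$ produces the sign $\sgn(w)$, after which the $e$ pairs of rows can be treated separately. This proves the formula.

Let $E$ have type $z^0$, and choose $\xi_p'\in E^*$ for $p\in[6]$ and $\zeta_q'\in E_q$ for $q\in[12]$. Decomposing $E$ into eigenspaces shows that the matrices $m^{(s)}_{pq}=\xi_p'(t^s\zeta_q')$ form a point of $\mathcal Y$. So $\tilde f$ vanishes for $\xi_i=\xi'_{p_i}$ and $\zeta_i=\zeta'_{q_i}$. By its symmetry it vanishes identically. The vector $u_fv_E$ lies in the tensor product which has $E$ in the rows $a_i$, $\bigwedge^{\dim E_{q_i}-1}E_{q_i}$ in the rows $b_i$, and the determinant lines elsewhere. The operators $\Theta(\xi;\zeta)$ separate the points of this space. Hence $u_fv_E=0$.
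\end{proof}

\subsection{}\label{transfer}
For a polynomial matrix $\mathsf X$ and any $z\in\C^n$, let $m^{(s)}(\mathsf X,z)$ be the coefficient of $t^{-1}$ in the expansion of $t^s\mathsf X(t)/\prod_j(t-z_j)$ at infinity.

The tops of the polynomials vanishing on $\mathcal Y$ span an ideal. It is generated by finitely many $\bar f$, where each $f$ vanishes on $\mathcal Y$ and is homogeneous in rows and columns. \emph{We take $D$ at least as large as the ordinary degrees of these $f$.} This is possible because $\mathcal Y$ does not depend on $D$.

\begin{prop}
Under the assumptions of Lemma~\ref{red5} (ii), we have $\bar f\big(m(X(t;x,0),0)\big)\in\lie j$ for every $f$ vanishing on $\mathcal Y$.
\end{prop}
\begin{proof}
It is enough to treat the chosen generators $f$. For $(x,z)$ near the origin of $\C^6\times\C^n$ let $E=(\C[t]/\prod_j(t-z_j))^6$, trivialized by the powers of $t$. Let $X_q\in E$ be the $q$--th column of $X(t;x,z)$, and let $E_q'$ be the submodule generated by $X_1,\dots,X_q$.

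We first estimate $\dim E_q'$ at the origin. Put $q'=\min(q,6)$ and let $J$ be the cyclic interval of length six ending in $q$. Then $\kappa_j(J)=q'-r_j(q)$. By Proposition~\ref{arcs} and Laplace expansion, some $q'\times q'$ minor of the first $q$ columns of $X^0$ has order at most $\sum_j(q'-r_j(q))$ at $t=0$. The Smith normal form gives
$$\dim E_q'\ge nq'-\sum_j(q'-r_j(q))=\sum_jr_j(q).$$
Choose nested bases of the $E'_q$ at the origin, consisting of vectors $t^sX_p$ with $p\le q$. Near the origin let $E_q\subseteq E_q'$ be the span of the same vectors. At a point $(x',z')$ of a ray, Proposition~\ref{arcs} shows that $E_q'$ meets the $j$--th eigenspace in dimension at most $r_j(q)$. So there $E_q=E_q'$, and $E$ has type $z'$.

Let $\xi_p'\in E^*$ take the coefficient of $t^{-1}$ in the $p$--th coordinate divided by $\prod_j(t-z_j)$. Let $\Theta$ be the operator for $\xi_i=\xi'_{p_i}$ and $\zeta_i=X_{q_i}$. Fix a linear form $\ell$ with $\ell(v_E)\ne0$ at the origin. For $u\in\bu$ put
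$$\phi_u(x,z)=\ell(\Theta uv_E)/\ell(v_E).$$
This function is holomorphic near the origin and linear in $u$. By Lemma~\ref{howe}, $\phi_{u_{\bar f}}$ equals $\bar f(m(X,\cdot))$ on all rays. Applying \eqref{star} to each $z^\nu$ and passing to the limit, we get
\begin{equation}\label{congr}
\phi_{u_{\bar f}}(x,0)\equiv\bar f\big(m(X(t;x,0),0)\big)\pmod{\lie j}.
\end{equation}

Let $\sigma$ be the degree of $\bar f$. By Lemma~\ref{howe} and Lemma~\ref{basic} (ii), $u_f$ is a limit of elements $u^\nu=\sum_{s\le\sigma}u_s^\nu\in\mathbf J(z^\nu)$ of the same weight, with $u^\nu_s$ of degree $s$. In particular $u_\sigma^\nu\to u_{\bar f}$. We have $\sum_s\ep^{\sigma-s}u_s^\nu\in\mathbf J(\ep z^\nu)$. Hence $\sum_s\ep^{\sigma-s}\phi_{u_s^\nu}(\ep x,\ep z^\nu)=0$ for $x\in\Sigma(z^\nu,y)$. By \eqref{star}, $\phi_{u_\sigma^\nu}(x,0)\in\lie j(z^\nu)$. In the limit we obtain $\phi_{u_{\bar f}}(x,0)\in\lie j$, and \eqref{congr} finishes the proof.
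\end{proof}

\subsection{Proof of Lemma~\ref{red5} (ii)}
Let $\mathbb A$ be the space of polynomial $6\times12$ matrices of degree less than $n'$, where $n'$ exceeds both $n$ and the degree of $X(t;x,z)$ in $t$. Let $\mathcal Z\subset\mathbb A\times\C$ be the closure of
$$\{(\mathsf X,\ep)\mid\ep\ne0,\ \mathsf X(\ep z_j^0)\in Z_j\text{ for all }j\}.$$
The matrices $m^{(s)}=m^{(s)}(\mathsf X,\ep z^0)$, the quotient of $\mathsf X$ by $\prod_j(t-\ep z_j^0)$, and $\ep$ are coordinates on $\mathbb A\times\C$. By partial fractions, the condition defining $\mathcal Z$ reads $(\ep^{-s}m^{(s)})_s\in\mathcal Y$. So $\mathcal Z$ is irreducible, and its ideal is generated by the homogenizations of the polynomials vanishing on $\mathcal Y$. The same polynomials generate its ideal in the ring of holomorphic germs at $(X^0,0)$. Proposition~\ref{transfer} therefore gives, for any such germ $\Psi$,
\begin{equation}\label{germ}
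\Psi|_{\mathcal Z}=0\quad\Longrightarrow\quad\Psi(X(t;x,0),0)\in\lie j .
\end{equation}

For $a\in\mathcal T$ and $\mathsf X$ near $X^0$, Weierstrass preparation and Proposition~\ref{arcs} give
$$\Delta_a(\mathsf X(t))=\mathsf c_a(t,\mathsf X)\,\mathsf W_a(t,\mathsf X).$$
Here $\mathsf W_a$ is monic of degree $\deg W_a$, and $\mathsf c_a$ is a unit with $\mathsf c_a(t,X^0)=c_a$. Let $\sigma_k(\mathsf X)$ be the sum of the roots of $\mathsf W_{h_k}$. Define holomorphic functions near $(X^0,0)\in\mathbb A\times\C^n$ by
$$\tau_k(\mathsf X,z)=\sigma_k(\mathsf X)-\sum_j\kappa_j(h_k)z_j,\qquad
\eta_k(\mathsf X,z)=-\frac{\prod_{a\in\mathcal N_k}\mathsf c_a(\tau_k,\mathsf X)}{\prod_{a\in\mathcal N_k'}\mathsf c_a(\tau_k,\mathsf X)} .$$
At a point $(x',z')$ of a ray, Proposition~\ref{arcs} gives $\tau(X,z')=x'$ and $\eta(X,z')=y$. By \eqref{star} and passage to the limit,
\begin{equation}\label{taueta}
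\tau_k(X(t;x,0),0)\equiv x_k,\qquad\eta_k(X(t;x,0),0)\equiv y_k\pmod{\lie j}.
\end{equation}

Now let $(\mathsf X,\ep)\in\mathcal Z$ be near $(X^0,0)$ with $\ep\ne0$, and evaluate $\tau$ and $\eta$ at $(\mathsf X,\ep z^0)$. By \eqref{order} and a count of degrees, $\mathsf W_a=W_a(t;\tau,\ep z^0)$ for all $a\in\mathcal T$.

Assume in addition that each $\Delta_{h_k}(\mathsf X(t))$ has order exactly $\kappa_j(h_k)$ at each $\ep z_j^0$; this means $\tau_k\ne\ep z_j^0$. The condition is Zariski open, and it holds at the points given by the rays of $z^0$. As $\mathcal Z$ is irreducible, it holds on a subset which is dense in the classical topology. At $t=\tau_k$ the minor $\Delta_{h_k}$ vanishes, and hence so does $H_k$. By Lemma~\ref{minors} (iii), the triple $(\tau,\ep z^0,\eta)$ satisfies \eqref{bethe}. Since $\tau_k\ne\ep z_j^0$, we conclude that
$$\tau/\ep\in\Sigma(z^0,\eta).$$

Let $g\in\lie j(z^0)$ be homogeneous. By the choice of $y$, there is a homogeneous polynomial $G(x,\ep;y')$ in $(x,\ep)$, with coefficients holomorphic in $y'$ near $y$, such that $G(x,1;y')$ vanishes on $\Sigma(z^0,y')$ and $G(x,0;y)=g$. The germ
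$$\Psi(\mathsf X,\ep)=G\big(\tau(\mathsf X,\ep z^0),\ep;\eta(\mathsf X,\ep z^0)\big)$$
vanishes on a dense subset of $\mathcal Z$ near $(X^0,0)$, and therefore on $\mathcal Z$. Now \eqref{germ} and \eqref{taueta} give $g\in\lie j$. \hfill$\Box$

\section{Appendix}\label{section6}

We prove the two statements used in Section~\ref{section5}.

\subsection{}\label{tropical}
Functions like $\kappa_j$ appear in the work of Rietsch and Williams \cite{RW} on valuations of Pl\"ucker coordinates. We verify directly the property that we need.

\begin{lem}
Let $\kappa=\kappa_j$, let $S\subset[12]$ have four elements, and let $a<b<c<d$ lie outside $S$. Then
$$\kappa(Sac)+\kappa(Sbd)=\min\{\kappa(Sab)+\kappa(Scd),\ \kappa(Sad)+\kappa(Sbc)\}.$$
\end{lem}
\begin{proof}
Let $\psi(q)=|Sbd\cap[q]|-r_j(q)$, with maximum $\mu=\kappa(Sbd)$. Let $\chi_1,\chi_2,\chi_3$ be the indicator functions of $[a,b)$, $[b,c)$, $[c,d)$. The corresponding functions for $Sac$, $Sab$, $Scd$, $Sad$, $Sbc$ are
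$$\psi+\chi_1+\chi_3,\qquad\psi+\chi_1+\chi_2+\chi_3,\qquad\psi-\chi_2,\qquad\psi+\chi_1,\qquad\psi+\chi_3 .$$
If $\psi$ attains its maximum on $[a,b)\cup[c,d)$, then $\kappa(Sac)=\kappa(Sab)=\mu+1$, $\kappa(Scd)=\mu$ and $\kappa(Sad)+\kappa(Sbc)\ge2\mu+1$. Otherwise $\kappa(Sac)=\kappa(Sad)=\kappa(Sbc)=\mu$ and $\kappa(Sab)+\kappa(Scd)\ge2\mu$. In both cases the identity holds.
\end{proof}

\subsection{}\label{arrangement}
Recall the arrangement $\mathcal L(z)\subset\C^6$ from Section~\ref{red5}.

\begin{lem}
The polynomials of degree at most $9$ vanishing on $\mathcal L(z)$ form a space of dimension $c-\varrho(z)$, where $c$ does not depend on $z$.
\end{lem}
\begin{proof}
Let $S=\C[\ep,x_1,\dots,x_6]$, with homogeneous maximal ideal $\lie m$. Let $\hat P_k(t,\ep)$ be the homogenization of $P_k$. Put
$$\lie a_k=\big(x_k-x_{k+1},\ \hat P_k(x_k,\ep)\big),\qquad\lie a=\lie a_1\cdots\lie a_6 .$$
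Let $\mathcal K$ be the tensor product of the six resolutions $S(-3)\to S(-1)\oplus S(-2)$ of the ideals $\lie a_k$.

Let $\lie p\ne0$ be a prime containing exactly $r$ of the $\lie a_k$. Then $\mathcal K_{\lie p}$ is homotopy equivalent to a free complex of length $r$. There are three cases for $r\ge1$.
\begin{itemize}
\item If $\ep\notin\lie p$, the corresponding edges of the hexagon are disjoint, because the $P_k$ are pairwise coprime. So $\lie p$ has height at least $2r$.
\item If $\ep\in\lie p$ and $r\le5$, then $\lie p$ contains $x_k$ for all endpoints $k$ of these edges. So it has height at least $r+2$.
\item If $\ep\in\lie p$ and $r=6$, then $\lie p=\lie m$ has height $7$.
\end{itemize}
The height always exceeds $r$. By the acyclicity lemma of Peskine and Szpiro (see \cite{BH}), $\mathcal K$ resolves $\bigotimes_k\lie a_k$. By the Auslander--Buchsbaum formula this module has positive depth at every non--zero prime. So it is torsion free and equals $\lie a$. In particular, the Hilbert function of $\lie a$ does not depend on $z$.

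In the second case $\lie a_{\lie p}$ has depth at least $2$, so $\lie p$ is not associated to $S/\lie a$. Hence the $\ep$--torsion of $S/\lie a$ is $H^0_{\lie m}(S/\lie a)=H^1_{\lie m}(\lie a)$. For $\ep=1$, the ideal $\lie a$ is locally a product of ideals of affine subspaces in disjoint sets of variables. So it is the radical ideal of $\mathcal L(z)$. The dimension in question is therefore $\dim\lie a_9+\dim H^1_{\lie m}(\lie a)_9$.

By local duality, $H^1_{\lie m}(\lie a)$ is the graded dual of $\operatorname{Ext}^6_S(\lie a,S(-7))$. The last term of $\mathcal K$ is $S(-18)$, so
$$\operatorname{Ext}^6_S(\lie a,S(-7))=\Big(S\big/\textstyle\sum_k\lie a_k\Big)(11)=\big(\C[t,\ep]/(\hat P_1,\dots,\hat P_6)\big)(11).$$
Thus $\dim H^1_{\lie m}(\lie a)_9$ is the dimension of the part of degree $2$ of $\C[t,\ep]/(\hat P_1,\dots,\hat P_6)$. This equals $3-\varrho(z)$.
\end{proof}

\begin{thebibliography}{99}

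\bibitem{AK} E.~Ardonne and R.~Kedem. Fusion products of Kirillov--Reshetikhin modules and fermionic multiplicity formulas. \emph{J. Algebra} 308 (2007).

\bibitem{BK} T.~Backhaus and D.~Kus. The PBW filtration and convex polytopes in type $\tt B$. \emph{J. Pure Appl. Algebra} 223 (2019). arXiv:1504.06522.

\bibitem{BaK} L.~Barth and D.~Kus. Graded decompositions of fusion products in rank two. \emph{Kyoto J. Math.} 62 (2022).

\bibitem{BH} W.~Bruns and J.~Herzog. \emph{Cohen--Macaulay rings}. Cambridge University Press, 1993.

\bibitem{CL} V.~Chari and S.~Loktev. Weyl, Demazure and fusion modules for the current algebra of $\lie{sl}_{r+1}$. \emph{Adv. Math.} 207 (2006).

\bibitem{CV} V.~Chari and R.~Venkatesh. Demazure modules, fusion products and $Q$--systems. \emph{Comm. Math. Phys.} 333 (2015).

\bibitem{DK} P.~Di Francesco and R.~Kedem. Proof of the combinatorial Kirillov--Reshetikhin conjecture. \emph{Int. Math. Res. Not.} (2008). arXiv:0710.4415.

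\bibitem{EGH} D.~Eisenbud, M.~Green and J.~Harris. Cayley--Bacharach theorems and conjectures. \emph{Bull. Amer. Math. Soc.} 33 (1996).

\bibitem{FL} B.~Feigin and S.~Loktev. On generalized Kostka polynomials and the quantum Verlinde rule. \emph{Amer. Math. Soc. Transl. Ser. 2} 194 (1999). arXiv:math/9812093.

\bibitem{FFL1} E.~Feigin, G.~Fourier and P.~Littelmann. PBW filtration and bases for irreducible modules in type $\tt A_n$. \emph{Transform. Groups} 16 (2011).

\bibitem{FFL2} E.~Feigin, G.~Fourier and P.~Littelmann. PBW filtration and bases for symplectic Lie algebras. \emph{Int. Math. Res. Not.} (2011).

\bibitem{FFL3} E.~Feigin, G.~Fourier and P.~Littelmann. Favourable modules: filtrations, polytopes, Newton--Okounkov bodies and flat degenerations. \emph{Transform. Groups} 22 (2017).

\bibitem{FFLv} J.~Flake, G.~Fourier and V.~Levandovskyy. Gr\"obner bases for fusion products. arXiv:2003.05639.

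\bibitem{FG} V.~Fock and A.~Goncharov. Moduli spaces of local systems and higher Teichm\"uller theory. \emph{Publ. Math. IH\'ES} 103 (2006).

\bibitem{FZ} S.~Fomin and A.~Zelevinsky. Cluster algebras I: foundations. \emph{J. Amer. Math. Soc.} 15 (2002).

\bibitem{Fo} G.~Fourier. New homogeneous ideals for current algebras: filtrations, fusion products and Pieri rules. \emph{Mosc. Math. J.} 15 (2015).

\bibitem{G} A.~Gornitskii. Essential signatures and canonical bases of irreducible representations of the group $G_2$. \emph{Math. Notes} 97 (2015).

\bibitem{KM} A.~Khoroshkin and Ie.~Makedonskyi. On fusion product and $N!/k$--conjecture. arXiv:2610.07461.

\bibitem{KL} D.~Kus and P.~Littelmann. Fusion products and toroidal algebras. \emph{Pacific J. Math.} 278 (2015).

\bibitem{M} I.~Makhlin. FFLV--type monomial bases for type $B$. \emph{Algebr. Comb.} 2 (2019). arXiv:1610.07984.

\bibitem{Na} M.~Nagata. On the 14--th problem of Hilbert. \emph{Amer. J. Math.} 81 (1959).

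\bibitem{Nao} K.~Naoi. Tensor products of Kirillov--Reshetikhin modules and fusion products. \emph{Int. Math. Res. Not.} (2017).

\bibitem{OPS} S.~Oh, A.~Postnikov and D.~Speyer. Weak separation and plabic graphs. \emph{Proc. Lond. Math. Soc.} 110 (2015). arXiv:1109.4434.

\bibitem{RW} K.~Rietsch and L.~Williams. Newton--Okounkov bodies, cluster duality, and mirror symmetry for Grassmannians. \emph{Duke Math. J.} 168 (2019).

\bibitem{Sc} J.~Scott. Grassmannians and cluster algebras. \emph{Proc. Lond. Math. Soc.} 92 (2006).

\bibitem{St} R.~Steinberg. Nagata's example. In \emph{Algebraic groups and Lie groups}, Cambridge University Press, 1997.

\end{thebibliography}
\end{document}
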